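\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spn}{span}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\newcommand{\brac}[1]{\langle#1\rangle}

\begin{document}

\title[High moments of holomorphic Hecke cusp forms]{High moments of holomorphic Hecke cusp forms on the vertical geodesic and the modular surface}
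\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every holomorphic Hecke cusp form of large weight $k$ and every sufficiently large $p$, we prove asymptotic formulas for the $p$-th moment on the vertical geodesic and on the modular surface. The main step is the pointwise bound $k^{1/4-\delta}$ away from the top of the cusp. It comes from an amplified fourth moment in a single weight, whose off-diagonal term is a twisted horocycle integral in the space of four-dimensional lattices. An elementary covering argument shows that such integrals decay polynomially at every base point.
\end{abstract}

\maketitle

\section{Introduction}

Let $H_k$ be an orthonormal basis of holomorphic Hecke cusp forms of even weight $k$ on $X=\SL_2(\Z)\backslash\mathbb H$, equipped with the measure $dxdy/y^2$. For $f\in H_k$ we write $F(z)=y^{k/2}f(z)$, and $\lambda_f(n)$ denotes the normalized Hecke eigenvalues. Holowinsky and Soundararajan \cite{HS} proved that $|F|^2$ equidistributes on $X$ as $k\to\infty$. Young expects the same on the vertical geodesic.

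\begin{conj}[{\cite[Conjecture 1.1]{You}}]\label{young}
For smooth, compactly supported $\psi\colon\R^+\to\R$ we have
\[
\int_0^\infty|F(iy)|^2\psi(y)\frac{dy}y\to\frac3\pi\int_0^\infty\psi(y)\frac{dy}y\qquad\text{as }k\to\infty .
\]
\end{conj}

Zenz \cite{Zen} computed the corresponding quantum variance over all weights $k\asymp K$ and deduced the conjecture for almost all forms. Sun and Zhang \cite{SZ} shortened the range of weights. Much less is known for an individual form. Blomer, Khan and Young \cite{BKY} gave a non-trivial upper bound for the mass on the geodesic. They also observed that the cusp forces
\begin{equation}\label{bky}
\|F\|_p\gg k^{\frac14-\frac3{2p}-\epsilon}.
\end{equation}
This should be sharp for $p\ge6$, because $F$ is expected to be $O(k^\epsilon)$ away from the cusp. See \cite{HLWY} for a random model, and \cite{HH} for recent work on $L^p$-norms of cusp forms.

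As far as we know, no moment of $F$ on the geodesic, and no moment of order $p>2$ on $X$, has been evaluated asymptotically for all forms. We do this for the high moments. Put
\[
A_f=\Big(\frac{\pi k}8\Big)^{1/4}L(1,\sym^2f)^{-1/2}.
\]

\begin{thm}\label{moments}
There is an absolute constant $p_0$ such that for every fixed real $p\ge p_0$ and every $f\in H_k$,
\begin{align*}
\int_0^\infty|F(iy)|^p\frac{dy}y&=\big(1+O_p(k^{-1})\big)\frac{4\pi^{1/2}}{p^{1/2}}\,\frac{A_f^p}{k^{1/2}}\sum_{n\ge1}\frac{|\lambda_f(n)|^p}{n^{p/2}},\\
\int_X|F(z)|^p\frac{dxdy}{y^2}&=\big(1+O_p(k^{-1})\big)\frac{8\pi^{3/2}}{p^{1/2}}\,\frac{A_f^p}{k^{3/2}}\sum_{n\ge1}\frac{|\lambda_f(n)|^p}{n^{p/2-1}}.
\end{align*}
In particular, the exponent in \eqref{bky} is sharp for $p\ge p_0$.
\end{thm}

The obstacle is the sup-norm problem. Xia \cite{Xia} showed that $\|F\|_\infty=k^{1/4+o(1)}$, where the lower bound comes from $y\asymp k$. Khayutin and Steiner \cite{KS} (see also \cite{KNS}) proved the sharp estimate $\sum_{f\in H_k}|F(z)|^4\ll k^{1+\epsilon}$ on compact sets, which again gives the exponent $1/4$. Neither result excludes a peak in the bulk of $X$ as high as the one in the cusp. We exclude it.

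\begin{thm}\label{pointwise}
There is an absolute constant $\delta>0$ such that
\[
|F(x+iy)|\ll k^{1/4-\delta}
\]
for all $f\in H_k$, all real $x$ and all $1/2\le y\le k^{3/4}$.
\end{thm}

This gives cancellation among the Hecke eigenvalues in every interval near $k$ of length somewhat less than $\sqrt k$.

\begin{cor}\label{short}
Fix $C\ge1$. Uniformly for $f\in H_k$, $k/C\le N\le Ck$, $L\le\sqrt k$ and real $x$,
\[
\sum_{N<n\le N+L}\lambda_f(n)e(nx)\ll_Ck^{1/2-\delta/2}.
\]
\end{cor}

All these results are unconditional. Our $\delta$ is effective but extremely small, so $p_0$ is very large. Conjecture \ref{young} itself remains open.

\section{Comparing the cusp with the bulk}

We have $f(z)=a_f(1)\sum_n\lambda_f(n)(4\pi n)^{(k-1)/2}e(nz)$, where we take $a_f(1)>0$, and
\[
a_f(1)^2=\frac{2\pi^2}{\Gamma(k)L(1,\sym^2f)}.
\]
We use Deligne's bound $|\lambda_f(n)|\le d(n)$ and the estimate $L(1,\sym^2f)=k^{o(1)}$ (see \cite{HL}) throughout. Stirling's formula gives
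\begin{equation}\label{peaks}
F(z)=c_kA_f\sum_{n\ge1}\frac{\lambda_f(n)}{\sqrt n}\,\Omega\Big(\log\frac{4\pi ny}k\Big)e(nx),\qquad\Omega(u)=e^{-\frac k2(e^u-1-u)},
\end{equation}
with a constant $c_k=1+O(1/k)$. The function $\Omega$ is essentially a Gaussian of width $k^{-1/2}$. Only $O(k^\epsilon(1+\sqrt k/y))$ terms matter, all with $n\asymp k/y$. For $y\ge1/2$ this yields Xia's bound
\begin{equation}\label{xia}
F(z)\ll k^{\epsilon}\big(k^{1/4}y^{-1/2}+k^{-1/4}y^{1/2}\big).
\end{equation}

The right-hand side reaches $k^{1/4}$ in two places. In the cusp, at $y\asymp k$, a single term dominates and the bound is attained. These isolated peaks produce the main terms of Theorem \ref{moments}. In the bulk, at $y\asymp1$, the bound comes from estimating $\sqrt k$ terms trivially, and we must show that they cancel. By \eqref{xia}, it suffices to treat heights up to an arbitrarily small power of $k$.

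\section{High Level Sketch}

Following \cite{KS}, we view $\sum_f|F(z)|^4$ as the squared norm of the cusp form with coefficients $\sum_f\lambda_f(n)|F(z)|^2$. By the Bergman kernel, such a coefficient is a sum of $e^{-ik\theta(\gamma)}$ over the integer matrices $\gamma$ of determinant $n$ that are close to a rotation about $z$, with angle $\theta(\gamma)$. We insert an amplifier as in \cite{IS} and arrive at sums of the shape
\begin{equation}\label{sketch}
\sum_{m_2^2\det\gamma_1=m_1^2\det\gamma_2}e^{-ik(\theta(\gamma_1)+\theta(\gamma_2))}.
\end{equation}
For small $m_1,m_2$ there are about $k$ terms. Counting them recovers the exponent $1/4$, and any power saving suffices to go beyond it.

The determinant equation says that $m_2\gamma_1+m_1\gamma_2$ and $m_2\gamma_1-m_1\gamma_2$ are orthogonal. This condition is invariant under $\SL_4(\R)$, and \eqref{sketch} becomes
\[
k\int_0^\pi\varphi(a_kr_\theta\Lambda)e^{2ik\theta}\,d\theta .
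\]
Here $\Lambda\subset\R^4$ is a lattice depending on $z$, the function $\varphi$ is defined on the space of lattices, and $a_kr_\theta$ is a large circle in a copy of $\SL_2(\R)$.

The angles for which $a_kr_\theta\Lambda$ has a very short vector make up the diagonal term. It comes from a few rational subspaces, much as in the work of Eskin, Margulis and Mozes \cite{EMM}. The congruence conditions imposed by the amplifier make it small.

The remaining angles make up the off-diagonal term. For quotients of $\SL_2(\R)$, twisted integrals of this kind were bounded by Reznikov \cite{Rez}, Venkatesh \cite{Ven}, Tanis and Vishe \cite{TV}, and Flaminio, Forni and Tanis \cite{FFT}. Their methods rely on equidistribution or on spectral theory. Our circle is far from horospherical, and its distribution depends on the Diophantine nature of $z$.

We count instead the \emph{bad} horocycle segments, along which $\varphi$ correlates with the character. Suppose that there are $M^d$ of length $M$, at the natural resolution. A bad segment of length $M^2$ consists of about $M$ bad segments of length $M$. Any two of these determine it up to a M\"obius reparametrization, just as two points determine a line. By Bessel's inequality, few reparametrizations can be bad. So there are at most $M^{2d}/M^2=(M^2)^{d-1}$ bad segments of length $M^2$. Each step lowers $d$ by one, and eventually no bad segment is left. This argument is a finitary relative of the entropy comparison of Margulis and Tomanov \cite{MT}.

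\section{Proof of Theorems \ref{moments} and \ref{pointwise}}

\subsection{Setup}

Until Section \ref{final} we fix a small $\varepsilon>0$ and a point $z=x+iy$ with $|x|\le1/2$ and $1/2\le y\le k^\varepsilon$. The weight $k$ is large. We write $A\lle B$ if $A\ll_\varepsilon k^{C\varepsilon}B$ with $C$ absolute. The parameter $P$ is a fixed, sufficiently small power of $k$. We take $\varepsilon$ so small that all the factors $k^{C\varepsilon}$ that occur are below $P^{1/2}$.

Let $V=M_2(\R)$ and $\cO=M_2(\Z)$, with identity matrix $\mathbf1$. Let $V_0$ and $\cO_0$ be their traceless parts. Put $\sigma=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$. For $\gamma\in V$ with $\sigma^{-1}\gamma\sigma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we define
\[
\alpha(\gamma)=\frac{a+d+i(b-c)}{\sqrt2},\qquad\beta(\gamma)=\frac{a-d+i(b+c)}{\sqrt2}.
\]
Then $2\det\gamma=|\alpha(\gamma)|^2-|\beta(\gamma)|^2$, and $\Re\alpha=0$ on $V_0$. The lattice $\cO$ is self-dual for the form
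\[
\brac{v,w}=\det(v+w)-\det v-\det w=\Re\big(\alpha(v)\overline{\alpha(w)}-\beta(v)\overline{\beta(w)}\big).
\]
The symbol $\perp$ always refers to this form. In particular $\mathbf1^\perp=V_0$.

The coordinates $(\Re\alpha,\Im\alpha,\Re\beta,\Im\beta)$ identify $V$ with Euclidean $\R^4$, and $|\cdot|$ denotes the resulting length. The lattice $\cO$ has covolume $1$ and a basis of vectors of length $\lle1$. Hence a unit ball contains $\lle1$ points of $\cO$, and the non-zero elements of $\bigwedge^j\cO$ have length $\gge1$.

Applying a Hecke operator to the Bergman kernel gives the classical formula (see \cite{Zag})
\begin{equation}\label{bergman}
\vartheta(n):=\sum_{f\in H_k}\lambda_f(n)|F(z)|^2=\frac{k-1}{8\pi\sqrt n}\,\Theta(n),\qquad\Theta(n)=\sum_{\substack{\gamma\in\cO\\\det\gamma=n}}\Big(\frac{\sqrt{2n}}{\alpha(\gamma)}\Big)^k.
\end{equation}
Each term has modulus $(1+|\beta(\gamma)|^2/2n)^{-k/2}$. For $n\le k^2$, the terms with $|\beta(\gamma)|\gg k^\varepsilon\sqrt{n/k}$ therefore contribute $O(k^{-100})$ in total.

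\subsection{Reduction to a Correlation Sum}

We first compare a cusp form with its first Fourier coefficients.

\begin{lem}\label{norms}
Let $c_f\in\mathbb C$ for $f\in H_k$, put $c(n)=\sum_fc_f\lambda_f(n)$, and let $f_0\in H_k$. Then
\begin{gather}
\frac1k\sum_{n\le2k}|c(n)|^2\lle\sum_f|c_f|^2\lle\frac1k\sum_{n\le k}|c(n)|^2,\label{twosided}\\
|c_{f_0}|^2\lle\frac1k\sum_{k/P\le n\le k}|c(n)|^2+\frac1P\sum_f|c_f|^2.\label{isolate}
\end{gather}
\end{lem}

\begin{proof}
The form $g=\sum_fc_ff/a_f(1)$ satisfies $\|g\|^2=k^{o(1)}\Gamma(k)\sum_f|c_f|^2$. Its mass in a strip of width one between the heights $Y_1$ and $Y_2$ is
\begin{equation}\label{strip}
\sum_{n\ge1}|c(n)|^2\int_{4\pi nY_1}^{4\pi nY_2}t^{k-2}e^{-t}\,dt.
\end{equation}
The integrand has total mass $\Gamma(k)/(k-1)$, and its tails outside $[k/2,2k]$ are exponentially small. Since $|c(n)|^2\le k\,d(n)^2\sum_f|c_f|^2$, these tails are negligible.

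The strip above height $1/100$ covers $X$ with bounded multiplicity, and the strip above height $1/2$ contains a fundamental domain. This gives \eqref{twosided}.

For \eqref{isolate}, split the integral $\brac{g,f_0}=c_{f_0}/a_{f_0}(1)$ at height $P/100$ and apply Cauchy--Schwarz to both parts. By \eqref{strip}, the mass of $g$ in the lower part involves only $k/P\le n\le k$. By \eqref{strip} and Deligne's bound, the mass of $f_0$ in the upper part is $\lle1/P$.
\end{proof}

The next bound is due to Khayutin and Steiner \cite{KS}. We include a proof since we let $y$ grow.

\begin{lem}\label{fourth}
We have $\sum_f|F(z)|^4\lle k$. Moreover, $\sum_{n\le2k}\vartheta(nr)^2\lle k^2$ for every integer $1\le r\le k$.
\end{lem}

\begin{proof}
By \eqref{twosided} and \eqref{bergman}, the fourth moment is $\lle k\sum_{n\le k}\Theta(n)^2/n$. It suffices to show, for $N\le k$, that there are $\lle N$ pairs with $0<\det\gamma=\det\gamma'\le N$ and $|\beta(\gamma)|,|\beta(\gamma')|\le k^\varepsilon$.

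Write $2\gamma=t\mathbf1+\xi$ with $t\in\Z$ and $\xi\in\cO_0$, and similarly for $\gamma'$. There are $\lle\sqrt N$ choices for each of $t,\xi,\xi'$, and $t^2-t'^2=\det\xi'-\det\xi$. If this difference is non-zero, the divisor bound leaves $\lle1$ choices for $t,t'$ once $\xi,\xi'$ are given. Otherwise $t'=\pm t$ and $\xi'=\pm\xi+O(k^\varepsilon)$. Both cases contribute $\lle N$.

The second claim follows from the first, from \eqref{twosided} with $c_f=|F(z)|^2\lambda_f(r/e)$, and from the relation $\lambda_f(nr)=\sum_{e\mid(n,r)}\mu(e)\lambda_f(n/e)\lambda_f(r/e)$.
\end{proof}

Let $0\le\nu\le1$ be a function with Lipschitz constant $O(P)$ that equals $1$ on $[1/P,1]$ and vanishes outside $[1/2P,2]$. Define
\[
\mathcal S(m_1,m_2)=\sum_n\frac{\nu(n/k)}n\,\Theta(nm_1^2)\Theta(nm_2^2).
\]

\begin{lem}\label{amplify}
Let $\mathcal P$ consist of all but $O(\log k)$ of the primes in $[P,2P]$, and let $\Delta\ge1$. Suppose that $|\mathcal S(\ell_1^j,\ell_2^j)|\lle\Delta P$ for $j=1,2$ and all distinct $\ell_1,\ell_2\in\mathcal P$. Then $|F_0(z)|^4\lle\Delta k/P$ for every $f_0\in H_k$.
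\end{lem}

\begin{proof}
The identity $\lambda(\ell^2)^2=1+\lambda(\ell^2)+\lambda(\ell^4)$ shows that one of $|\lambda_{f_0}(\ell^2)|$ and $|\lambda_{f_0}(\ell^4)|$ is at least $1/4$. So for some $j\in\{1,2\}$ there is a set of $\gg P/\log P$ numbers $m=\ell^j$, with $\ell\in\mathcal P$, such that $|\lambda_{f_0}(m^2)|\ge1/4$. Below, $m$ runs over this set, and $x_m$ is the sign of $\lambda_{f_0}(m^2)$.

Take $c_f=|F(z)|^2\sum_mx_m\lambda_f(m^2)$. Then $c_{f_0}\gge P|F_0(z)|^2$ and $\sum_f|c_f|^2\lle kP^2$. The Hecke relations give
\[
c(n)=\sum_mx_m\vartheta(nm^2)+\sum_mx_m\sum_{1<d\mid(n,m^2)}\vartheta\Big(\frac nd\cdot\frac{m^2}d\Big).
\]
For each $n\le k$ the second sum has $O(\log k)$ terms. By Cauchy--Schwarz and Lemma \ref{fourth}, its square summed over $n\le k$ is $\lle k^2P$. For the first sum we open the square and use Lemma \ref{fourth} when $m_1=m_2$:
\[
\sum_n\nu\Big(\frac nk\Big)\Big(\sum_mx_m\vartheta(nm^2)\Big)^2\lle k^2P+k^2\sum_{m_1\ne m_2}\frac{|\mathcal S(m_1,m_2)|}{m_1m_2}\lle\Delta k^2P.
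\]
Now \eqref{isolate} gives $P^2|F_0(z)|^4\lle\Delta kP$.
\end{proof}

\subsection{Passing to the Space of Lattices}

Fix $m_i=\ell_i^j$ as in Lemma \ref{amplify}, and write $q=2m_1m_2$ and $\mathcal S=\mathcal S(m_1,m_2)$. For $\gamma_1,\gamma_2\in\cO$ put
\[
v=m_2\gamma_1+m_1\gamma_2,\qquad w=m_2\gamma_1-m_1\gamma_2.
\]
Since $(m_1,m_2)=1$, we have $\brac{v,w}=0$ if and only if there is an integer $n$ with $\det\gamma_i=nm_i^2$ for $i=1,2$. Thus $\mathcal S$ is a sum over
\[
\mathcal Z=\{(v,w)\in\cO^2:\ \brac{v,w}=0,\ \ v+w\in2m_2\cO,\ \ v-w\in2m_1\cO\}.
\]

The group $G=\SL_4(\R)$ acts on $V$ through our coordinates. Define $g^\vee$ by $\brac{gv,g^\vee w}=\brac{v,w}$, and put $g\cdot(v,w)=(gv,g^\vee w)$. The set $\mathcal Z$ is invariant under the principal congruence subgroup of level $q$ in $\SL(\cO)$. We embed $\SL_2(\R)$ in $G$ as the upper left block and write
\[
a_T=\begin{pmatrix}T^{1/2}&0\\0&T^{-1/2}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad r_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\\sin\theta&\cos\theta\end{pmatrix},\qquad g_\theta=a_kr_\theta .
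\]
Then $a_T^\vee=a_T^{-1}$ and $r_\theta^\vee=r_\theta$. Fix a Lipschitz function $0\le\kappa\le1$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

\begin{lem}\label{lattice}
There is an absolute constant $C_1\ge1$ such that the following holds with $\rho=P^{C_1}$. There is a function $\Psi\ll P$ on $V\times V$, supported in $|v|,|w|\le\rho$ and with Lipschitz constant at most $\rho$, such that
\begin{equation}\label{circle}
\mathcal S=2\int_0^\pi e^{2ik\theta}\sum_{(v,w)\in\mathcal Z}\Psi\big(g_\theta\cdot(v,w)\big)\,d\theta+O(1).
\end{equation}
Call a pair in $\mathcal Z$ \emph{active} at $\theta$ if its term is non-zero. Each pair is active on a set of measure at most $1/k$. This set is empty unless
\begin{equation}\label{sizes}
|\alpha(\gamma_i)|\ll m_i\sqrt k\quad\text{and}\quad|\beta(\gamma_i)|\ll m_ik^\varepsilon\qquad(i=1,2).
\end{equation}
\end{lem}

\begin{proof}
For $(v,w)\in V\times V$ set
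\[
B=|\beta(v)|^2+|\beta(w)|^2,\quad N=|\alpha(v)|^2+|\alpha(w)|^2-B,\quad Z=\alpha(w)^2-\alpha(v)^2,\quad n=\frac N{2q^2}.
\]
On $\mathcal Z$ this is the integer $n$ from above. There we also have $Z=-2q\,\alpha(\gamma_1)\alpha(\gamma_2)$ and $2B/q^2=\sum_i|\beta(\gamma_i)|^2/m_i^2$. As $k$ is even, the pair contributes $n^{-1}\nu(n/k)(N/Z)^k$ to $\mathcal S$.

Let $\chi(t)=\max(1-|t|,0)$ and
\[
\Phi(v,w)=\frac kn\,\nu\Big(\frac nk\Big)\,\kappa\Big(\frac B{k^{2\varepsilon}q^2}\Big)\,\chi(k\arg Z)\Big(\frac NZ\Big)^k.
\]
The factor $\kappa$ affects only negligible terms. The rotation $r_\theta$ fixes $N$ and $B$, and multiplies $Z$ by $e^{2i\theta}$. Hence \eqref{circle} and the claims about active pairs hold for the function $(v,w)\mapsto\Phi(a_k^{-1}\cdot(v,w))$. It remains to find its support on the cone $\brac{v,w}=0$ and to bound its derivatives.

Let $v_i,w_i$ be the coordinates of $(v,w)$, and put
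\[
E=w_1^2+v_2^2,\qquad E'=w_2^2+v_1^2,\qquad J=w_1w_2-v_1v_2,\qquad J'=v_1w_1+v_2w_2.
\]
Then $EE'=J^2+J'^2$. At the point $a_k^{-1}\cdot(v,w)$ we have
\[
N=kE+E'/k-B,\qquad Z=kE-E'/k+2iJ.
\]
Suppose that $\brac{v,w}=0$ and that $\Phi$ is non-zero at this point. From $\Re Z>0$ we get $kE\asymp N+B$, so $P^{-O(1)}\le E\le P^{O(1)}$. From $|\arg Z|\le1/k$ we get $|J|\le E$, and orthogonality gives $|J'|\le B$. Hence $E'\le P^{O(1)}$.

Consider now any region of the form $|v|,|w|,E^{-1}\le P^{O(1)}$. There we have $N/Z=1+h/k$ with
\[
h=\frac{2E'/k-B-2iJ}{Z/k}=-\frac{B+2iJ}E+O\Big(\frac{P^{O(1)}}k\Big).
\]
So $(N/Z)^k\ll1$, and the gradients of $h$, $n/k$ and $k\arg Z$ are at most $P^{O(1)}$. We obtain $\Psi$ by multiplying by a Lipschitz cutoff that is supported in such a region and equals $1$ on the support found above.
\end{proof}

For a unimodular lattice $\Lambda\subset\R^4$, let $\hgt(\Lambda)$ be the reciprocal of the smallest covolume of a non-zero sublattice, of any rank. A lattice and its dual have the same height, and $\hgt(g\Lambda)=(1+O(\|g-I\|))\hgt(\Lambda)$ for $g$ near $I$. By Minkowski's second theorem, $\Lambda$ has $\ll\rho^4\hgt(\Lambda)$ points of length at most $\rho$. Consequently
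\begin{equation}\label{count}
\#\{(v,w)\in\mathcal Z:\ \Psi(g\cdot(v,w))\ne0\}\ll\rho^8\hgt(g\cO)^2.
\end{equation}

We truncate at height $\rho^{36}$, and put
\[
\varphi(g)=\kappa\Big(\frac{\hgt(g\cO)}{\rho^{36}}\Big)\sum_{(v,w)\in\mathcal Z}\Psi\big(g\cdot(v,w)\big).
\]
The off-diagonal and diagonal terms are
\[
\mathcal{OD}=2\int_0^\pi\varphi(g_\theta)e^{2ik\theta}\,d\theta,\qquad
\mathcal D=\int_{\substack{0\le\theta\le\pi\\\hgt(g_\theta\cO)\ge\rho^{36}}}\#\{\text{pairs active at }\theta\}\,d\theta .
\]
Lemma \ref{lattice} gives
\begin{equation}\label{split}
\mathcal S=\mathcal{OD}+O(1+P\mathcal D).
\end{equation}

\subsection{Auxiliary Lemmas}

This section is independent of modular forms. We write $\|\cdot\|$ for the operator norm. Note that $\|g^{-1}\|\le\|g\|^3$ for $g\in G$.

\begin{lem}[Non-divergence]\label{nondiv}
Let $R\ge2$, $\|g\|\le R$ and $M\ge1$. For all $s\in[-1,1]$ outside a set of measure $1/(4R)$ there is $\gamma\in\SL_4(\Z)$ with $\|a_Mu_sg\gamma\|\le R^{O(1)}$. The same holds with $r_\theta$, $\theta\in[0,\pi]$, in place of $u_s$.
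\end{lem}

\begin{proof}
We use the following case of \cite[Theorem 5.2]{KM}. Let $h\colon\R\to G$ and $0<c\le1/4$. Suppose that for every non-zero $\omega\in\bigwedge^j\Z^4$, $1\le j\le4$, the vector $h(s)\omega$ is an affine function of $s$ and $\sup_{|s|\le1}|h(s)\omega|\ge c$. Then the set of $s\in[-1,1]$ for which $h(s)\Z^4$ has a non-zero vector shorter than $t$ has measure $O(t/c)$.

As a representation of $\SL_2(\R)$, each $\bigwedge^j\R^4$ is a sum of trivial and standard representations. So $h(s)=a_Mu_sg$ satisfies the hypothesis with $c=R^{-O(1)}$. A unimodular lattice without non-zero vectors shorter than $t$ has a basis of vectors of length $O(t^{-3})$. This proves the first claim.

For $|\theta|\le\pi/4$ we have $r_\theta=bu_{-\tan\theta}$ with $b$ bounded and lower triangular, so $a_Mba_M^{-1}$ is bounded. Covering $[0,\pi]$ by two arcs of length $\pi/2$ gives the second claim.
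\end{proof}

For a function $\phi$ on $G$ and $M\ge1$ put
\[
\mathcal I_M(g)=\int_0^1\phi(a_Mu_sg)e^{-2iMs}\,ds,\qquad\mathcal J_M(g)=\sup_{\gamma\in\SL_4(\Z)}|\mathcal I_M(g\gamma)|.
\]
The next lemma is the key to the whole proof.

\begin{lem}[Twisted horocycle integrals]\label{twisted}
There is an absolute constant $C_2$ with the following property. Let $R\ge2$. Let $\phi\colon G\to\mathbb C$ be right invariant under a subgroup of index at most $R$ in $\SL_4(\Z)$, and suppose that
\[
|\phi(g)|\le1,\qquad|\phi(bg)-\phi(g)|\le R\|b-I\|\qquad(b,g\in G).
\]
Then $\mathcal J_M(g)<1/R$ whenever $\|g\|\le R$ and $M\ge R^{C_2}$.
\end{lem}

\begin{proof}
Let $\mathcal E(M,R)$ be the set of $g$ with $\|g\|\le R$ and $\mathcal J_M(g)\ge1/R$. Let $\mathcal B(M,K)$ be the set of $b=(b_{ij})\in G$ such that
\[
\|b\|\le K,\qquad|b_{21}|\le K/M,\qquad|b_{ij}|,|b_{ji}|\le KM^{-1/2}\quad\text{for }i\le2<j.
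\]
For an integer $d$ consider the following statement.
\begin{quote}
$(S_d)$ There is $C$ such that, for all $R$ and $\phi$ as in the lemma and all $M\ge1$, the set $\mathcal E(M,R)$ is covered by at most $R^CM^d$ sets of the form $\mathcal B(M,R^C)h$ with $h\in G$.
\end{quote}
Statement $(S_{16})$ is trivial: divide each matrix entry into intervals of length $1/M$. Statement $(S_{-1})$ shows that $\mathcal E(M,R)$ is empty for $M>R^C$, which is the lemma. So it suffices to deduce $(S_{d-1})$ from $(S_d)$ for $0\le d\le16$.

Assume $(S_d)$. We cover $\mathcal E=\mathcal E(T,R)$, where $T=M^2$. We may suppose that $M$ exceeds any fixed power of $R$, since otherwise $(S_{16})$ suffices.

\smallskip
\emph{Step 1: a bad segment has many bad pieces.} From $a_Mu_{s'}a_Mu_s=a_Tu_{s+s'/M}$ we get
\[
\mathcal I_T(g)=\int_0^1e^{-2iTs}\,\mathcal I_M(a_Mu_sg)\,ds+O(1/M).
\]
Let $g\in\mathcal E$. Then $\mathcal J_M(a_Mu_sg)\ge1/(4R)$ on a set of $s\in[0,1]$ of measure at least $1/(2R)$. By Lemma \ref{nondiv}, there is a subset $S(g)$ of measure at least $1/(4R)$ on which $a_Mu_sg\gamma\in\mathcal E(M,R^{O(1)})$ for some $\gamma\in\SL_4(\Z)$ depending on $s$.

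By $(S_d)$ we can write $a_Mu_sg\gamma=bh$. Here $b\in\mathcal B(M,R^{O(1)})$, and $h$ lies in a set of at most $R^{O(1)}M^d$ elements that does not depend on $g$ or $s$. Thus
\[
u_sg=b'h',\qquad b'=a_M^{-1}ba_M,\qquad h'=a_M^{-1}h\gamma^{-1}.
\]
The definition of $\mathcal B$ shows that $\|b'\|\le R^{O(1)}$. It also shows that the off-diagonal entries of $b'$ in the first row and in the second column are at most $R^{O(1)}/M$.

In particular $\|h'\|\le R^{O(1)}$. Two such $h'$ with the same $h$ differ by an integer matrix of norm at most $R^{O(1)}$. So $h'$ lies in a fixed set $\mathcal H$ with $\#\mathcal H\le R^{O(1)}M^d$. For each $s\in S(g)$ choose one such $h'$ and call it $h'(s)$.

Let $\mathbf r_i$ be the rows of $g$ and $\mathbf c_i$ the columns of $g^{-1}$. The first row of $u_sg$ is $\mathbf r_1+s\mathbf r_2$, and the second column of $(u_sg)^{-1}$ is $\mathbf c_2-s\mathbf c_1$. By the shape of $b'$, up to an angle $R^{O(1)}/M$ we have
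\begin{equation}\label{flag}
\mathbf r_1+s\mathbf r_2\parallel\text{the first row of }h'(s),\qquad\mathbf c_2-s\mathbf c_1\parallel\text{the second column of }h'(s)^{-1}.
\end{equation}

\smallskip
\emph{Step 2: two points determine a line.} Consider the pair of planes
\[
\Pi(g)=\big(\spn(\mathbf r_1,\mathbf r_2),\ \spn(\mathbf c_1,\mathbf c_2)\big).
\]
Replacing $s$ by $s'$ turns each of the vectors $\mathbf r_1+s\mathbf r_2$ and $\mathbf c_2-s\mathbf c_1$ through an angle of at least $|s-s'|R^{-O(1)}$. So by \eqref{flag}, for a given $g$, each fibre of $s\mapsto h'(s)$ has diameter at most $R^{O(1)}/M$.

The pairs $(s,s')\in S(g)^2$ with $|s-s'|\ge1/(16R)$ have measure at least $1/(32R^2)$. They therefore produce at least $M^2R^{-O(1)}$ distinct pairs $(h'(s),h'(s'))\in\mathcal H^2$. By \eqref{flag} again, each of these pairs determines $\Pi(g)$ up to an error $R^{O(1)}/M$. Taking a maximal separated subset, we see that $\Pi(\mathcal E)$ is covered by at most
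\[
R^{O(1)}(\#\mathcal H)^2M^{-2}\le R^{O(1)}T^{d-1}
\]
balls of radius $R^{O(1)}/M$.

Let $\tau=cR^{-2}$ with a small absolute $c>0$. The $(i,j)$ entry of $g'g^{-1}$ is $\mathbf r_i'\mathbf c_j$. Hence the two off-diagonal $2\times2$ blocks of $g'g^{-1}$ are bounded by $R^{O(1)}$ times the distance between $\Pi(g)$ and $\Pi(g')$. After a further subdivision, we can thus partition $\mathcal E$ into at most $R^{O(1)}T^{d-1}$ classes with the following two properties.
\begin{itemize}
\item For $g,g'$ in the same class, $g'g^{-1}=I+O(\tau)$, and its off-diagonal blocks are $O(\tau T^{-1/2})$.
\item For each class there is a single $\gamma\in\SL_4(\Z)$ with $|\mathcal I_T(g\gamma)|\ge1/R$ for all $g$ in the class.
\end{itemize}

\smallskip
\emph{Step 3: few reparametrizations are bad.} Fix a class and an element $g_*$ of it. Every $g$ in the class can be written as $g=bhg_*$, where $h\in\SL_2(\R)$ and both $b$ and $h$ are $I+O(\tau)$. Here the upper left block of $b$ is scalar, and its off-diagonal blocks are $O(\tau T^{-1/2})$. Then $a_Tu_sb(a_Tu_s)^{-1}=I+O(\tau)$ for $s\in[0,1]$.

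Moreover $u_sh=\bar bu_{s'}$, where $\bar b=I+O(\tau)$ is lower triangular and
\[
s=\mathsf m_h(s'):=\frac{h_{11}s'-h_{12}}{h_{22}-h_{21}s'}.
\]
Since $a_T\bar ba_T^{-1}=I+O(\tau)$, the Lipschitz bound and a change of variables give
\[
\mathcal I_T(g\gamma)=\int_0^1\phi(a_Tu_sg_*\gamma)\,e^{-2iT\mathsf m_h(s)}\,ds+O(R\tau).
\]
So a single function, bounded by $1$, has inner product at least $1/(2R)$ in modulus with each of the unit vectors $e_h=e^{2iT\mathsf m_h}\in L^2[0,1]$.

For two such elements $h,h'$ put $\tilde h=hh'^{-1}$. Then $\mathsf m_h=\mathsf m_{\tilde h}\circ\mathsf m_{h'}$ and $|\mathsf m_{\tilde h}''|\asymp|\tilde h_{21}|$. Taking $\mathsf m_{h'}(s)$ as the variable and applying the second derivative test, we find
\[
\brac{e_h,e_{h'}}\ll(T|\tilde h_{21}|)^{-1/2}.
\]

Consider $n$ elements of the class for which pairwise $|\tilde h_{21}|\ge C'R^4/T$, with $C'$ a large absolute constant. The Cauchy--Schwarz inequality gives $(n/2R)^2\le n+n^2/(8R^2)$, so $n\le8R^2$.

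Choose a maximal family of this kind. For each $g=bhg_*$ in the class, the family contains some $g'=b'h'g_*$ with $|\tilde h_{21}|<C'R^4/T$. The upper left block of $gg'^{-1}=b\tilde hb'^{-1}$ is a bounded multiple of $\tilde h$ plus $O(1/T)$, and its off-diagonal blocks are $O(T^{-1/2})$. Hence $g\in\mathcal B(T,R^{O(1)})g'$.

Altogether, $\mathcal E$ is covered by at most $R^{O(1)}T^{d-1}$ sets of the required form. This is $(S_{d-1})$.
\end{proof}

\subsection{Bounding the Off-Diagonal}

\begin{lem}\label{offdiag}
There is an absolute $\eta_0>0$ such that $\mathcal{OD}\ll1$ for $P\le k^{\eta_0}$.
\end{lem}

\begin{proof}
Write $\cO=g_*\Z^4$ with $g_*\in G$ and $\|g_*\|\lle1$. By Lemma \ref{lattice} and \eqref{count}, there is $R_0=P^{O(1)}$ such that $\phi(g)=\varphi(gg_*^{-1})/R_0$ satisfies the hypotheses of Lemma \ref{twisted} for every $R\ge R_0$.

Let $M=\sqrt k$. For $s\in[0,1]$ a direct computation gives
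\[
a_kr_{-s/M}=\big(I+O(1/M)\big)a_Mu_sa_M.
\]
In the definition of $\mathcal{OD}$ we replace $\theta$ by $\theta-s/M$ and average over $s$. This yields
\[
\mathcal{OD}=2R_0\int_0^\pi e^{2ik\theta}\,\mathcal I_M(a_Mr_\theta g_*)\,d\theta+O(R_0^2/M).
\]
By Lemma \ref{nondiv} there is $R=R_0^{O(1)}\ge R_0$ such that, outside a set of $\theta$ of measure $1/R_0$, the coset $a_Mr_\theta g_*\SL_4(\Z)$ contains an element of norm at most $R$. If $\eta_0$ is small, then $M\ge\max(R^{C_2},R_0^2)$. Lemma \ref{twisted} then bounds the integrand by $1/R$ for these $\theta$.
\end{proof}

\subsection{Bounding the Diagonal}

We decrease $\eta_0$ so that $\rho^{36}\le k^{1/4}$. Call $z$ \emph{$Q$-special} if there is a non-zero $\xi\in\cO_0$ with
\[
|\xi|\le Q,\qquad|\beta(\xi)|\le Q/\sqrt k.
\]
Geometrically, $z$ is then very close to a CM point of small discriminant.

We shall use the following facts about a rank three lattice of covolume $\asymp1$ and a symmetric convex body with successive minima $\mu_1\le\mu_2\le\mu_3$. The body contains
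\[
\ll\frac1{\mu_1}+\frac1{\mu_1\mu_2}+\frac1{\mu_1\mu_2\mu_3}
\]
non-zero lattice points, and the last term is comparable to its volume. If we count only primitive points, the first term may be replaced by $1$. In rank two, the number of primitive points is $\ll1+\text{area}/\text{covolume}$.

\begin{lem}\label{generic}
Suppose that $z$ is not $Q$-special for $Q=\rho^{36}$. Then $\mathcal D\lle1$, provided that $\ell_1$ avoids a set of $O(\log k)$ primes depending only on $z$, $k$ and $Q$.
\end{lem}

\begin{proof}
The commutator identifies $\bigwedge^2V_0$ with $V_0$. It multiplies lengths by a constant and maps $\bigwedge^2\cO_0$ into $\cO_0$. Also $[\xi,\xi']\perp\xi,\xi'$, and
\begin{equation}\label{comm}
|\alpha([\xi,\xi'])|\asymp\big|\Im\big(\beta(\xi)\overline{\beta(\xi')}\big)\big|,\qquad|\beta([\xi,\xi'])|\ll|\alpha(\xi)||\xi'|+|\xi||\alpha(\xi')|.
\end{equation}

\smallskip
\emph{Exceptional subspaces.} Up to sign, there is at most one primitive $\xi_0\in\cO_0$ with
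\begin{equation}\label{xizero}
|\xi_0|\le Q^{2/5},\qquad|\alpha(\xi_0)|\le Q^{2/5}/\sqrt k.
\end{equation}
Indeed, by \eqref{comm} the commutator of two independent ones would make $z$ $Q$-special. If $\xi_0$ exists, then $0<|\det\xi_0|\le Q$, and we require $\ell_1\nmid\det\xi_0$. Call a rational subspace \emph{exceptional} if it is $\Q\mathbf1$, or $\spn(\mathbf1,\xi_0)$, or the orthogonal complement of one of these.

Let $W$ be exceptional and let $(v,w)\in\mathcal Z\cap(W\times W^\perp)$. The orthogonal projections of $\cO$ to $W$ and $W^\perp$ have denominators prime to $\ell_1$. So $v-w\in m_1\cO$ implies $v,w\in m_1\cO$, and hence $\gamma_1\in m_1\cO$. By \eqref{sizes} there are $\lle k$ choices for $\gamma_1/m_1$. Since $v+w=2m_2\gamma_1$, the matrix $\gamma_1$ determines the pair. Each pair is active on a set of measure at most $1/k$, so these pairs contribute $\lle1$ to $\mathcal D$.

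\smallskip
\emph{Reduction to counting subspaces.} For a rational subspace $W$, let $\omega_W$ generate the top exterior power of $\cO\cap W$. Then $|g_\theta\omega_W|$ is the covolume of $g_\theta(\cO\cap W)$, and by duality also that of $g_\theta^\vee(\cO\cap W^\perp)$.

Let $(v,w)$ be active at $\theta$, where $\hgt(g_\theta\cO)\ge\rho^{36}$, and let the height be attained by the subspace $W_0$. Put $W=(W_0+\Q v)\cap w^\perp$. Then $v\in W$ and $w\in W^\perp$. Each of the two operations increases the covolume by a factor of at most $\rho$, so
\[
|g_\theta\omega_W|\le\rho^2/\hgt(g_\theta\cO)\le\rho^{-34}.
\]
In particular $1\le\dim W\le3$. By \eqref{count}, the pairs for which $W$ is not exceptional contribute to $\mathcal D$ at most a constant times
\begin{equation}\label{Wsum}
\rho^{12}\sum_{W\text{ not exceptional}}\ \int_{|g_\theta\omega_W|\le\rho^{-34}}\frac{d\theta}{|g_\theta\omega_W|^2}.
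\end{equation}

Write $\omega_W=\omega^0+\omega^1$, where $\omega^0$ is fixed by $\SL_2(\R)$ and $\omega^1$ lies in a sum of standard representations. For some angle $\theta_W$ we have
\[
|g_\theta\omega_W|\gg|\omega^0|+|\omega^1|/\sqrt k+\sqrt k\,|\omega^1|\,|\sin(\theta-\theta_W)|.
\]
If $W$ contributes to \eqref{Wsum}, then $|\omega^0|\le\rho^{-34}$, and so $|\omega^1|\asymp|\omega_W|$. Let $h$ be the least power of two that is at least $\max(1,|\omega_W|)$. Let $b$ be the least power of two that is at least $\max(|\omega^0|,h/\sqrt k)$. Then $b\le\rho^{-33}$, and the integral in \eqref{Wsum} is $\lle1/Y$, where
\[
Y=\sqrt k\,hb\ge h^2.
\]

There are $O(\log^2k)$ possible pairs $(h,b)$. It therefore suffices to show that the number of non-exceptional $W$ with $|\omega_W|\le h$ and $|\omega^0|\le b$ is
\begin{equation}\label{goal}
\lle Y\big(b+Q^{-1/3}\big).
\end{equation}

\smallskip
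\emph{Lines and hyperplanes.} Passing from $W$ to $W^\perp$ preserves $|\omega_W|$ and $|\omega^0|$, so we only consider lines. Here $2\omega_W=t\mathbf1+\xi$ with $t\ll h$ and $0\ne\xi\in\cO_0$. The vector $\xi$ lies in the tube $|\alpha|\le2h$, $|\beta|\le2b$.

Since $z$ is not $Q$-special, the first minimum of this tube satisfies $1/\mu_1\ll\max(h,\sqrt kb)/Q=\sqrt kb/Q$. The wedge product of vectors attaining the first two minima has length $\ll\mu_1\mu_2hb$, so $1/(\mu_1\mu_2)\lle hb$. The volume of the tube is $\ll hb^2$. The number of lines is therefore $\lle h(\sqrt kb/Q+hb)\le Y(Q^{-1}+b)$.

\smallskip
\emph{Planes.} Write $4\omega_W=\mathbf1\wedge\xi+\omega'$ with $\xi\in\cO_0$ and $\omega'\in\bigwedge^2\cO_0$. Let $\zeta\in\cO_0$ be the image of $\omega'$ under the commutator. The Pl\"ucker relation says that $\brac{\xi,\zeta}=0$. We also have $|\omega^0|\asymp|\alpha(\xi)|+|\alpha(\zeta)|$. So $\xi$ and $\zeta$ lie in a slab $|\alpha|\le Cb$, $|\beta|\le Ch$ in $V_0$. Let $\mu(\cdot)$ be the norm whose unit ball is this slab.

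If $\xi_1,\xi_2\in\cO_0$ are independent, we apply \eqref{comm} to their commutator. Since $z$ is not $Q$-special, we get
\begin{equation}\label{area}
\mu(\xi_1)\mu(\xi_2)\gg\min\Big(\frac Q{h^2},\frac Q{\sqrt k\,hb}\Big)=\frac QY.
\end{equation}
Hence, for $\mu\le1$,
\begin{equation}\label{prim}
\#\{\xi_1\in\cO_0\text{ primitive}:\ \mu(\xi_1)\le\mu\}\ll1+\mu^2Y(Q^{-1}+b).
\end{equation}

Suppose first that $\xi=0$ or $\zeta=0$. Then $W$ or $W^\perp$ equals $\spn(\mathbf1,\xi_1)$ for a primitive $\xi_1$ in the slab. If $Y\ge Q^{1/3}$, then \eqref{prim} gives \eqref{goal}. If $Y<Q^{1/3}$, then $\xi_1$ satisfies \eqref{xizero}, and $W$ is exceptional.

Now suppose that $\xi$ and $\zeta$ are non-zero multiples of primitive vectors $\xi_1$ and $\zeta_1$. Every non-zero lattice vector in the slab has $|\alpha|<|\beta|$, and so is not orthogonal to itself. Thus $\xi_1$ and $\zeta_1$ are independent. We split into $O(\log^2k)$ dyadic ranges $\mu(\xi_1)\asymp\mu$ and $\mu(\zeta_1)\asymp\mu'$. By symmetry we may assume that $\mu\le\mu'\le1$. Each pair $(\xi_1,\zeta_1)$ accounts for $\ll1/(\mu\mu')$ pairs $(\xi,\zeta)$.

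The lattice $\cO_0\cap\xi_1^\perp$ has covolume $\asymp|\xi_1|$. Since $|\alpha(\xi_1)|<|\beta(\xi_1)|$, its plane meets the slab in a region of area $\ll hb$. So each $\xi_1$ admits $\ll1+\mu'^2hb/|\xi_1|$ choices of $\zeta_1$. We now use \eqref{prim}, \eqref{area} and $\mu\gg|\xi_1|/h$. They show that a non-empty dyadic range contributes
\[
\ll\sum_{\xi_1}\frac1{\mu\mu'}\Big(1+\frac{\mu'^2hb}{|\xi_1|}\Big)\ll\frac1{\mu\mu'}+Y(Q^{-1}+b)+h^2b\sum_{\xi_1}\frac1{|\xi_1|^2}\lle Y(Q^{-1}+b).
\]
The last sum is $\lle1$, because the slab contains $\lle r^2$ lattice points of length at most $r$ for every $r\ge1$. This proves \eqref{goal}.
\end{proof}

\begin{lem}\label{special}
Suppose that $z$ is $Q$-special with $1\le Q\le P$. Then $\mathcal D\lle Q^{10}$.
\end{lem}

\begin{proof}
Let $\xi$ be as in the definition. Then $\tau=|\beta(\xi)|/|\alpha(\xi)|\lle Q/\sqrt k$, and $D=\det\xi$ is an integer with $1\le D\le Q^2$. The determinant is positive definite on $K=\spn(\mathbf1,\xi)$ and negative definite on $K^\perp$. The projections to these two planes are
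\[
\gamma'=\frac{\brac{\gamma,\mathbf1}}2\mathbf1+\frac{\brac{\gamma,\xi}}{2D}\xi,\qquad\gamma''=\gamma-\gamma'.
\]
For $\gamma\in\cO$, both $2D\gamma'$ and $2D\gamma''$ lie in $\cO$. With respect to the splitting into $\alpha$ and $\beta$, the map $\gamma\mapsto\gamma''$ has the block form
\[
\begin{pmatrix}O(\tau^2)&O(\tau)\\O(\tau)&I+O(\tau^2)\end{pmatrix}.
\]
It follows that $|g_\theta\gamma''|\lle Q^2|g_\theta\gamma|$. On the other hand, a non-zero $\gamma\in\cO\cap K^\perp$ has $|g_\theta\gamma|\ge|\beta(\gamma)|\gg|\gamma|\gge1$. Both statements also hold for $g_\theta^\vee$.

Suppose that $\hgt(g_\theta\cO)\ge\rho^{36}$. By Minkowski's theorem there are non-zero $v_0,w_0\in\cO$ with $|g_\theta v_0|,|g_\theta^\vee w_0|\ll\rho^{-12}$. The preceding estimates, applied to $2Dv_0''$ and $2Dw_0''$, force $v_0,w_0\in K$.

Let $(v,w)$ be active at $\theta$. The integers $\brac{v_0,w_0}$, $\brac{v,w_0}$ and $\brac{v_0,w}$ are $O(\rho^{-11})$, so they vanish. In the plane $K$ this gives $v'\parallel v_0\perp w'$. Hence $\brac{v',w'}=0$, and therefore also $\brac{v'',w''}=0$. So there are integers $n',n''$ with
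\[
\det(2D\gamma_i')=n'm_i^2,\qquad\det(2D\gamma_i'')=n''m_i^2\qquad(i=1,2).
\]

By \eqref{sizes} we have $|\gamma_i'|\ll m_i\sqrt k$ and $|\gamma_i''|\lle m_iQ$. Thus $|n'|\ll Q^4k$ and $|n''|\lle Q^6$. A definite integral binary quadratic form represents $n\ne0$ in at most $6d(|n|)$ ways, and represents $0$ once. So $n'$ and $n''$ leave $\lle1$ choices for $(\gamma_1,\gamma_2)$. In total there are $\lle Q^{10}k$ pairs, each active on a set of measure at most $1/k$.
\end{proof}

\subsection{Proof of the main theorems}\label{final}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Put $\eta=\eta_0/(396C_1)$ and $Q=k^{36C_1\eta}$, so that $Q^{11}=k^{\eta_0}$. First let $1/2\le y\le k^\varepsilon$.

If $z$ is not $Q$-special, take $P=k^\eta$, so that $Q=\rho^{36}$. Then \eqref{split} and Lemmas \ref{offdiag} and \ref{generic} give $|\mathcal S|\lle P$ once $O(\log k)$ primes are removed. Lemma \ref{amplify} yields $|F(z)|^4\lle k^{1-\eta}$.

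If $z$ is $Q$-special, take $P=Q^{11}$. Then \eqref{split} and Lemmas \ref{offdiag} and \ref{special} give $|\mathcal S|\lle Q^{10}P$. Lemma \ref{amplify} yields $|F(z)|^4\lle k/Q\le k^{1-\eta}$.

We now fix $\varepsilon$ so small that $|F(z)|\ll k^{1/4-\eta/8}$ in both cases. For $k^\varepsilon\le y\le k^{3/4}$, the bound \eqref{xia} gives $|F(z)|\ll k^{1/4-\varepsilon/4}$. The theorem follows with $\delta=\min(\eta/8,\varepsilon/4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moments}]
Take $p_0=\max(3/\delta,13)$. By the symmetry $y\mapsto1/y$, the integral over the geodesic is twice the integral over $y\ge1$. For the second integral we use the standard fundamental domain. By Theorem \ref{pointwise}, the region $y\le k^{3/4}$ contributes $O(k^{p/4-3}\log k)$ to both integrals, which is admissible.

Let $y\ge k^{3/4}$ and $u_n=\log(4\pi ny/k)$. At most one $n$ has $|u_n|\le k^{-1/3}$. All other terms in \eqref{peaks} together are $O_A(y^{-A})$ for every $A$. So we may integrate one peak at a time. On the $n$-th peak we have $dy/y=du_n$ and $dy/y^2=(4\pi n/k)e^{-u_n}du_n$. Laplace's method gives
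\[
\int_{|u|\le k^{-1/3}}\Omega(u)^pe^{-ju}\,du=\Big(\frac{4\pi}{pk}\Big)^{1/2}\big(1+O_p(k^{-1})\big)\qquad(j=0,1).
\]
All peaks with $n\le k^{1/4}/20$ lie entirely in $y\ge k^{3/4}$. Since $p\ge13$, the larger $n$ contribute $O(1/k)$ to the two series in the theorem, and each series is at least $1$. Summing over $n$ gives both formulas.
\end{proof}

\begin{proof}[Proof of Corollary \ref{short}]
The closed horocycle at height $y=k/(4\pi N)$ lies in a compact subset of $X$ depending only on $C$, so $F\ll k^{1/4-\delta}$ on it. Convolving \eqref{peaks} with a Dirichlet kernel, we obtain
\[
A_f\sum_{N<n\le N+L}\frac{\lambda_f(n)}{\sqrt n}\,\Omega\Big(\log\frac nN\Big)e(nx)\ll k^{1/4-\delta}\log k
\]
for all $L\le\sqrt k$. In this range the weight $n^{-1/2}\Omega(\log(n/N))$ is decreasing and $\asymp_Ck^{-1/2}$. Since $A_f=k^{1/4+o(1)}$, partial summation completes the proof.
\end{proof}

\end{document}
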